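\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{note}[thm]{Note}
\newtheorem{question}[thm]{Question}
\newcommand{\sharpL}{\#\mathsf{L}}
\newcommand{\FL}{\mathsf{FL}}
\newcommand{\GapL}{\mathsf{GapL}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Counting pattern avoiders without recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the number $a_n(\sigma)$ of permutations of length $n$ avoiding a single pattern $\sigma$. This sequence is in $\sharpL$ whenever it is P-recursive, and a question going back to Gessel asks whether it is always P-recursive. We show that it is not for at least $(1-o(1))(k-3)!$ patterns of length $k$, and for almost all layered patterns. For $\sigma=\alpha\oplus1\oplus\tau\oplus1\oplus\beta$, with $\tau$ sum-indecomposable of length at least two and $\alpha,\beta$ not both empty, we prove the stretched exponential bound $a_n(\sigma)\le\mu^n\exp(-cn^{1/3})$, where $\mu$ is the Stanley--Wilf limit. When $\alpha,\beta$ are empty and $\tau$ is decreasing, we show that $a_n(\sigma)/\mu^n$ decays faster than every power of $n$. This decides P-recursiveness for all layered patterns without adjacent interior layers of size at least two, and in particular for all patterns with three layers.
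\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Enumerative combinatorics looks for formulas for the sizes of natural families of objects. One of its best known problems is the following.
\begin{quote}\itshape
Fix a permutation $\sigma$, and let $a_n(\sigma)$ be the number of permutations of length $n$ that avoid the pattern $\sigma$. Find a formula for $a_n(\sigma)$.
\end{quote}
There are two ways of making ``formula'' precise. The first is computational. Guti\'errez, Ikenmeyer and Panova \cite[\S3]{GIP} ask for which $\sigma$ the function $1^n\mapsto a_n(\sigma)$ is in the log-space counting class $\sharpL$, or in $\GapL$, and they prove containment in $\sharpL$ for increasing patterns. The second asks for the sequence to be \emph{P-recursive}, that is, to satisfy a linear recurrence with polynomial coefficients. Recurrences are a main source of $\sharpL$ functions in \cite{GIP}, and every P-recursive counting sequence is in $\sharpL$ (Proposition~\ref{p:FL}). So a positive answer to the second question for all $\sigma$ would settle the first.

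We show that the second question has a negative answer for large families of patterns. Write $\mu(\sigma)=\lim a_n(\sigma)^{1/n}$ for the Stanley--Wilf limit and $\delta_d$ for the decreasing permutation of length $d$. The remaining terminology is in \S\ref{s:prelim}.

\begin{thm}[Stretched exponentials]\label{t:stretched}
Let $\sigma=\alpha\oplus1\oplus\tau\oplus1\oplus\beta$, where $\tau$ is sum-indecomposable of length at least $2$, and $\alpha,\beta$ are arbitrary permutations, not both empty. There is $c>0$ such that, for all large $n$,
\[a_n(\sigma)\le\mu(\sigma)^n\exp(-c\,n^{1/3}).\]
\end{thm}

\begin{thm}[One decreasing layer]\label{t:layer}
Let $\sigma=1\oplus\delta_d\oplus1$ with $d\ge2$. There is $c>0$ such that, for all large $n$,
\[a_n(\sigma)\le\mu(\sigma)^n\,n^{-c\log\log n}.\]
\end{thm}

Neither proof needs the value of $\mu(\sigma)$. The two bounds have the following consequences.

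\begin{thm}[P-recursiveness]\label{t:class}
For the patterns of Theorems~\ref{t:stretched} and~\ref{t:layer}, the sequence $a_n(\sigma)$ is not P-recursive. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item It is not P-recursive for at least $(1-o(1))(k-3)!$ patterns of length $k$, and for all but an exponentially small proportion of the layered patterns of length $k$.
\item Let $\sigma$ be layered, with no two adjacent interior layers both of size at least $2$. Then $a_n(\sigma)$ is P-recursive if and only if every interior layer has size $1$. In that case it is in $\sharpL$.
\end{enumerate}
\end{thm}

The shortest patterns covered are $1324$, $12435$ and $14325$. We prove upper bounds only, and we do not rule out containment in $\sharpL$ for any pattern. We leave the following problems open.
\begin{itemize}[leftmargin=2em]
\item \textbf{Question~\ref{q:stretch}.} Does a stretched exponential bound hold in Theorem~\ref{t:layer}?
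\item \textbf{Question~\ref{q:rest}.} Are $a_n(13425)$ and $a_n(132546)$ P-recursive?
\item \textbf{Question~\ref{q:L}.} Is there a pattern for which $a_n(\sigma)$ is in $\sharpL$ but is not P-recursive?
\end{itemize}

The question of P-recursiveness was raised by Gessel \cite{Gessel}, and a positive answer for all finite sets of patterns was conjectured by Noonan and Zeilberger \cite{NZ}. Garrabrant and Pak \cite{GP} disproved the conjecture with a very large set of patterns, and Zinn-Justin \cite{ZJ} recently gave counterexamples with few patterns. These results leave open the case of a single pattern, see \cite{Vatter}. For single patterns, B\'ona proved non-rationality and non-algebraicity in many cases \cite{Bona20,Bona24}. Numerical work predicts stretched exponentials for $1324$ \cite{CGZ} and for several patterns of length five \cite{CCGI}.

We build on several earlier ideas. The staircase, its greedy gridding, and the concatenation of gridded permutations were used for $1324$ by Bevan, Brignall, Elvey Price and Pantone \cite{BBEP}. The growth rate formula in Lemma~\ref{l:merge} comes from the theory of merges \cite{Bona07,CJS,APV}, and what we add to it is the error term. Lemma~\ref{l:strands} is a pattern theorem in the style of Kesten \cite{Kesten}. The new ingredients are an exponential cost for each cell of the staircase (Proposition~\ref{p:cost}) and an inequality that decouples the two sides of a cut (Proposition~\ref{p:glue}).

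The paper is organised as follows. In \S\ref{s:prelim} we recall what we need about patterns and recurrences, and in \S\ref{s:stair} we set up staircases. We prove Theorem~\ref{t:stretched} in \S\ref{s:stretched}, Theorem~\ref{t:layer} in \S\ref{s:layer}, and Theorem~\ref{t:class} in \S\ref{s:class}.

\section{Preliminaries}\label{s:prelim}

\subsection{Patterns}
We identify a permutation with its plot. Write $x\nearrow y$ if the point $y$ is above and to the right of $x$, and call such a pair an \emph{ascent}. The \emph{sum} $\alpha\oplus\beta$ places $\beta$ above and to the right of $\alpha$, and the \emph{skew sum} places it below and to the right. A permutation is \emph{sum-indecomposable} if it is not a sum of two nonempty permutations. If it has length at least $2$, then it neither begins with its minimum nor ends with its maximum. A permutation is \emph{layered} if it is a sum of decreasing permutations, its \emph{layers}. A layer is \emph{interior} if it is neither the first nor the last.

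The sequence $a_n(\sigma)$ is supermultiplicative \cite{Arratia} and exponentially bounded \cite{MT}. Hence $\mu(\sigma)$ exists and
\[a_n(\sigma)\le\mu(\sigma)^n\qquad\text{for all }n.\]
Backelin, West and Xin \cite{BWX} proved that $a_n(\delta_k\oplus\beta)=a_n(12\dots k\oplus\beta)$ for all $k$, $n$ and $\beta$. By symmetry the same holds for a last summand.

\subsection{Recurrences}
The class $\FL$ consists of the functions computable in logarithmic space. Its non-negative members are in $\sharpL$ \cite[\S2]{GIP}. The next statement is a routine consequence of log-space arithmetic.

\begin{prop}\label{p:FL}
If $(a_n)$ is a P-recursive sequence of non-negative integers, then $1^n\mapsto a_n$ is in $\FL$, and hence in $\sharpL$.
\end{prop}
\begin{proof}
Write $q_0(n)a_n=\sum_{i=1}^kq_i(n)a_{n-i}$ with integer polynomials $q_i$, where $q_0(n)>0$ for $n>n_0$. Then $a_n\prod_{n_0<i\le n}q_0(i)$ is a fixed linear combination of the entries of a product of $n-n_0$ integer $k\times k$ matrices. It has $O(n\log n)$ bits, and its residue modulo a prime of $O(\log n)$ bits can be computed with $O(k^2)$ counters. Chinese remaindering, iterated multiplication and division are in $\FL$ \cite{CDL,HAB}.
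\end{proof}

Our obstruction to P-recursiveness is also standard.

\begin{lem}\label{l:G}
Let $(a_n)$ be non-negative integers with $\lim a_n^{1/n}=\mu\in(0,\infty)$. If $a_n=O(\mu^nn^{-C})$ for every $C$, then $(a_n)$ is not P-recursive.
\end{lem}
\begin{proof}
Otherwise $f(x)=\sum a_nx^n$ is a $G$-function. By the Andr\'e--Chudnovsky--Katz theorem, its minimal differential equation has only regular singularities, with rational exponents \cite{Andre,FR}. So just left of $1/\mu$, the function $f$ is a finite sum of terms $(1-\mu x)^e\log^k(1-\mu x)\,g(x)$ with $e\in\mathbb Q$ and $g$ analytic at $1/\mu$. By Pringsheim's theorem $f$ is singular at $1/\mu$, so some derivative of this sum is unbounded as $x\uparrow1/\mu$. But by hypothesis every derivative of $f$ is bounded on $[0,1/\mu)$.
\end{proof}

\section{Staircases}\label{s:stair}

\subsection{Diagrams}
\begin{de}
A \emph{diagram} $T$ with $K$ cells consists of disjoint, possibly empty, sets of points $C_1,\dots,C_K$, and a linear order $\ell_j$ on $C_j\cup C_{j+1}$ for each $0\le j\le K$. Here $C_0=C_{K+1}=\emptyset$, and diagrams are taken up to isomorphism. We call $\ell_{j-1}$ the \emph{in-line} and $\ell_j$ the \emph{out-line} of the cell $C_j$. The permutation $\pi(T)$ has left-to-right order $\ell_1\ell_3\ell_5\cdots$ and top-to-bottom order $\ell_0\ell_2\ell_4\cdots$. The \emph{size} $|T|$ is the number of points.
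\end{de}
Thus the cells form a descending staircase: $C_2$ is below $C_1$, then $C_3$ is to the right of $C_2$, and so on. For $x,y$ in one cell, we say that $x$ is \emph{under} $y$ if $x$ precedes $y$ on the out-line and follows $y$ on the in-line. The following can be read off from the definition.

\begin{lem}[Ascents]\label{l:asc}
In an odd cell, $x$ is under $y$ if and only if $x\nearrow y$. In an even cell, $x$ is under $y$ if and only if $y\nearrow x$. Points $x\in C_j$ and $y\in C_{j+1}$ form an ascent if and only if $y$ precedes $x$ on $\ell_j$, and then the lower point is the one in the even cell. There are no other ascents. \qed
\end{lem}

A diagram is determined by its cell sizes together with $\pi(T)$. It is also determined by the patterns of its cells together with the way in which each line shuffles its two cells, and these data can be chosen freely.

\begin{lem}[Free staircases, cf.~\cite{APV}]\label{l:free}
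Let $A,B,\sigma$ be patterns. Suppose that $\pi(T)$ avoids $\sigma$ whenever the even cells of $T$ avoid $A$ and the odd cells avoid $B$. Then $\sqrt{\mu(\sigma)}\ge\sqrt{\mu(A)}+\sqrt{\mu(B)}$.
\end{lem}
\begin{proof}
Take $t$ even cells of size $p$ and $t$ odd cells of size $q$. This gives
\[a_{t(p+q)}(\sigma)\ge a_p(A)^ta_q(B)^t\tbinom{p+q}{p}^{2t-1}.\]
Let $t\to\infty$, and then let $p,q\to\infty$ with $p/q\to\sqrt{\mu(A)/\mu(B)}$.
\end{proof}

\subsection{Valid diagrams}
For the rest of this section, $\tau$ is sum-indecomposable of length at least $2$, and
\[\sigma=1\oplus\tau\oplus1,\qquad\mu=\mu(\sigma),\qquad z=1/\mu.\]
The \emph{cell conditions} say that odd cells avoid $\tau\oplus1$ and even cells avoid $1\oplus\tau$. A diagram is \emph{valid} if it satisfies the cell conditions and $\pi(T)$ avoids $\sigma$. Deleting points preserves validity. The \emph{weight} of $T$ is $z^{|T|}$.

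\begin{lem}[Occurrences]\label{l:occ}
Suppose that $T$ satisfies the cell conditions, and let $x\oplus S\oplus y$ be an occurrence of $\sigma$. Then $x$ lies in an even cell $E$, the point $y$ lies in an adjacent odd cell $O$, and $S\subseteq E\cup O$ meets both cells.
\end{lem}
\begin{proof}
By Lemma~\ref{l:asc}, if $x$ were in an odd cell then so would be $S\oplus y$, against the cell conditions. So $x$ is in an even cell $E$, and likewise $y$ is in an odd cell $O$, adjacent to $E$. A point of $S$ in an even cell shares its cell with $x$, and one in an odd cell shares its cell with $y$. The cell conditions exclude $S\subseteq E$ and $S\subseteq O$.
\end{proof}

The \emph{concatenation} of two diagrams is obtained by concatenating their lines, adding empty cells if necessary.

\begin{lem}[Concatenation]\label{l:concat}
A concatenation of valid diagrams is valid.
\end{lem}
\begin{proof}
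Each cell is a skew sum of cells of the factors, so the cell conditions hold. Consider an occurrence as in Lemma~\ref{l:occ}. Then $S\cap E$ is in the same factor as $x$, and $S\cap O$ is in the same factor as $y$. These two factors differ, since each factor is valid. Whether a point of $E$ and a point of $O$ from different factors form an ascent depends only on the two factors. As $x\nearrow y$, we get $S=(S\cap E)\oplus(S\cap O)$, which is impossible because $\tau$ is sum-indecomposable.
\end{proof}

The next lemma turns constructions into upper bounds in terms of the unknown constant $\mu$.

\begin{lem}[Amplification]\label{l:amp}
Let $\mathcal F$ be a finite set with positive weights $w$. Suppose that there are constants $K,C$ such that, for every $m$, the set $\mathcal F^m$ injects into the valid diagrams with $K$ cells, and the image of $(f_1,\dots,f_m)$ has weight at least $w(f_1)\cdots w(f_m)/C$. Then $\sum_{f\in\mathcal F}w(f)\le1$.
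\end{lem}
\begin{proof}
The images have size $O(m)$. There are at most $(N+1)^K\mu^N$ valid diagrams of size $N$ with $K$ cells. Hence $(\sum w(f))^m$ is bounded by a polynomial in $m$.
\end{proof}

\subsection{The cost of a cell}
Let $\pi$ be a nonempty permutation avoiding $\sigma$. As in \cite{BBEP}, let $C_1$ be the largest set of topmost points avoiding $\tau\oplus1$. Let $C_2$ be the largest set of leftmost remaining points avoiding $1\oplus\tau$, and continue alternately. Let $K(\pi)$ be the number of sets obtained.

\begin{lem}[Greedy diagram]\label{l:greedy}
These sets are the cells of a valid diagram $T$ with $\pi(T)=\pi$. For $1\le j<K(\pi)$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\ell_j$ begins with a point of $C_j$, and
\item the first point of $C_{j+1}$ on $\ell_{j+1}$ is not the last point of $\ell_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $j<K(\pi)$ be odd. The even case is its reflection in the anti-diagonal. Let $q$ be the highest point remaining after $C_j$. It is the lowest point of an occurrence $\Omega\subseteq C_j\cup\{q\}$ of $\tau\oplus1$. No point of $\pi$ is below and to the left of all of $\Omega$. The points of $C_{j-1}$ are to the left of $\Omega$, so they are above $q$. Hence $C_{j-1}$ is above and to the left of all the cells after $C_j$. Using this for all $j$ shows that the cells form a diagram, which is valid by construction.

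The last point of $\Omega$ lies in $C_j$, to the right of $q$. So $q$ is in $C_{j+1}$, of which it is the highest point, and (b) follows. Since $\tau$ does not begin with its minimum, the leftmost point of $\Omega$ lies in $C_j$. A point of $C_{j+1}$ to its left would be below and to the left of $\Omega$. This gives (a).
\end{proof}

\begin{prop}[Cost of a cell]\label{p:cost}
For $n\ge1$ we have $\sum_\pi(1+z)^{K(\pi)-1}\le n\mu^n$, where $\pi$ runs over the permutations of length $n$ avoiding $\sigma$.
\end{prop}
\begin{proof}
Call a valid diagram \emph{anchored} if $\ell_j$ begins with a point of $C_j$ whenever $j\ge1$ and $C_{j+1}\ne\emptyset$. Fix $s\ge1$. A concatenation of anchored diagrams with $|C_1|=s$ determines its factors. Indeed, $\ell_0$ splits into blocks of length $s$, and each point of $C_{j+1}$ is in the same factor as the last point of $C_j$ before it on $\ell_j$. By Lemmas~\ref{l:concat} and~\ref{l:amp}, the anchored diagrams with $|C_1|=s$ have total weight at most $1$.

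Take the greedy diagram of $\pi$ and a set $J\subseteq\{2,\dots,K(\pi)\}$. For each $j\in J$, add to $C_j$ a point that is first on $\ell_j$ and last on $\ell_{j-1}$. This point is under the rest of its cell. The cell conditions still hold, because $\tau$ neither begins with its minimum nor ends with its maximum. The new point forms no ascent with other cells, so the diagram is valid by Lemma~\ref{l:occ}. It is anchored by (a), and by (b) it determines $J$ and hence $\pi$. Therefore $\sum_\pi\sum_Jz^{n+|J|}\le n$.
\end{proof}

\section{Stretched exponentials}\label{s:stretched}

The \emph{width} of $\pi$ is the largest $h$ for which $\pi$ contains a sum of two permutations of length $h$. It cannot increase when points are deleted. Let $a_n(\sigma;H)$ count the permutations of length $n$ and width at most $H$ that avoid $\sigma$.

\begin{de}
A pattern $\sigma$ is \emph{wide} if there are $C,c>0$ with $a_n(\sigma;H)\le Cn\,\mu(\sigma)^ne^{-cn/H}$ for all $n,H\ge1$.
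\end{de}

We show that $1\oplus\tau\oplus1$ is wide, and that an interior summand $1$ penalises large widths. The stretched exponential is the compromise between these two effects.

\begin{lem}\label{l:wide}
If $\tau$ is sum-indecomposable of length at least $2$, then $\sigma=1\oplus\tau\oplus1$ is wide.
\end{lem}
\begin{proof}
Let $\nu=\max\{\mu(1\oplus\tau),\mu(\tau\oplus1)\}$. By Lemma~\ref{l:occ}, we may apply Lemma~\ref{l:free} with $(A,B)=(12,\tau\oplus1)$ and with $(A,B)=(1\oplus\tau,12)$. Hence $\mu\ge(1+\sqrt\nu)^2>\nu$. Choose $0<\varepsilon<1/2$ with $\nu e^{3\mathrm h(\varepsilon)}<\mu$, where $\mathrm h$ is the binary entropy in nats. By Proposition~\ref{p:cost}, at most $n\mu^n(1+z)^{1-\varepsilon n/H}$ avoiders have $K(\pi)>\varepsilon n/H$.

Suppose that $K(\pi)\le\varepsilon n/H$ and that $\pi$ has width at most $H$. Call a position on $\ell_j$ \emph{displaced} if it is one of the first $|C_j|$ positions and holds a point of $C_{j+1}$, or if it is a later position and holds a point of $C_j$. The two kinds are equally numerous. Each point of the first kind forms an ascent with each point of the second, so there are at most $H$ of each. Thus at most $2\varepsilon n$ of the $2n$ positions on the lines are displaced. The greedy diagram is determined by its cell sizes, its cell patterns and its displaced positions. So the number of such $\pi$ is at most $e^{\mathrm h(\varepsilon)n}\nu^ne^{2\mathrm h(\varepsilon)n}$, which is exponentially smaller than $\mu^n$.
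\end{proof}

\begin{lem}[Merges]\label{l:merge}
Let $\sigma=\alpha\oplus1\oplus\gamma$ with $\alpha,\gamma$ nonempty. Put $A=\alpha\oplus1$ and $B=1\oplus\gamma$. Then $\sqrt{\mu(\sigma)}=\sqrt{\mu(A)}+\sqrt{\mu(B)}$. If $A$ or $B$ is wide, then $\sigma$ is wide, and $a_n(\sigma)\le\mu(\sigma)^n\exp(-cn^{1/3})$ for some $c>0$ and all large $n$.
\end{lem}
\begin{proof}
Put $a=\mu(A)$, $b=\mu(B)$, $\Lambda=(\sqrt a+\sqrt b)^2$ and $\theta=\sqrt{a/\Lambda}$. Consider an occurrence of $\sigma$ in a diagram. If its middle summand $1$ lies in an even cell, that cell contains $A$, and otherwise an odd cell contains $B$. So $\mu(\sigma)\ge\Lambda$ by Lemma~\ref{l:free}.

Let $\pi$ avoid $\sigma$. Let $U$ be the set of points above and to the right of some occurrence of $\alpha$, and let $D$ be the other points. Then $D$ avoids $A$, the set $U$ avoids $B$, and no point of $D$ is above and to the right of a point of $U$. The permutation is determined by the patterns of $D$ and $U$ and by two words in $\{D,U\}^n$, which list its points from left to right and from top to bottom.

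Give words the product measure in which the letter $D$ has probability $\theta$. A pair of words, each with $p$ letters $D$ and $q$ letters $U$, has probability $a^pb^q/\Lambda^n$, and it arises from at most $a^pb^q$ avoiders. Hence $a_n(\sigma)\le\Lambda^n$, and so $\mu(\sigma)=\Lambda$.

By symmetry we may assume that $B$ is wide. By Hoeffding's inequality, the probability that $q<(1-\theta)n/2$ is exponentially small. So the number of avoiders for which $U$ has width at most $H$ is at most
\begin{equation}\label{e:narrow}
\Lambda^n\Big(e^{-c_1n}+\max_{(1-\theta)n/2\le q\le n}\frac{a_q(B;H)}{b^q}\Big)\le C_2n\Lambda^ne^{-c_2n/H}.
\end{equation}
The width of $U$ is at most that of $\pi$, so $\sigma$ is wide.

Now suppose that $U$ has width greater than $H$. Then some $x\in U$ has more than $H$ points of $U$ above it and to its right, and no point of $U$ below it and to its left. Let $d_1,u_1$ be the numbers of points of $D$ and $U$ to the left of $x$, and let $d_2,u_2$ be the numbers above $x$. Then $u_2-u_1>H$. Also $d_2\le d_1$, since no point of $D$ is above and to the right of $x$. Therefore
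\[\big((1-\theta)d_1-\theta u_1\big)-\big((1-\theta)d_2-\theta u_2\big)>\theta H.\]
Each bracket is a sum of independent centred variables along a prefix of one word, and one of the brackets exceeds $\theta H/2$ in absolute value. By Hoeffding's inequality and a union bound over prefixes, there are at most
\begin{equation}\label{e:broad}
4n\Lambda^ne^{-\theta^2H^2/(2n)}
\end{equation}
such avoiders. Add \eqref{e:narrow} and \eqref{e:broad}, with $H=n^{2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stretched}]
The pattern $1\oplus\tau\oplus1$ is wide by Lemma~\ref{l:wide}. If $\beta$ is nonempty, apply Lemma~\ref{l:merge} to $(1\oplus\tau)\oplus1\oplus\beta$. If $\alpha$ is nonempty, apply it next to $\alpha\oplus1\oplus(\tau\oplus1\oplus\beta)$.
\end{proof}

\section{One decreasing layer}\label{s:layer}

In this section $\tau=\delta_d$ with $d\ge2$, and $\sigma,\mu,z$ are as in \S\ref{s:stair}. There is no interior summand $1$ to force many cells, so we argue differently. We show that about $\log n$ cells each cost a factor that tends to infinity. To do so, we cut a diagram in two across all its cells. The same number of points must cross the cut as seen from either side, and such a coincidence is unlikely when these numbers are large.

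An \emph{antichain} is a subset of a cell in which no point is under another. We write $<$ for the order on $\ell_j$, also between sets. By Lemmas~\ref{l:asc} and~\ref{l:occ}, a diagram is valid if and only if it contains neither of the following.
\begin{enumerate}[label=(V\arabic*)]
\item An antichain of $d$ points, all under a point $y$.
\item Nonempty antichains $U\subseteq C_j$ under a point $u$ and $V\subseteq C_{j+1}$ under a point $v$, with $|U|+|V|=d$ and $v<U<V<u$.
\end{enumerate}
The \emph{mirror image} of a diagram reverses every line and the order of the cells. It preserves the relation ``under'', and hence validity.

\subsection{Cuts and strands}
A \emph{cut} is a choice of a gap $g_j$ in each line $\ell_j$, the two ends being allowed, such that no point is before the gap on its in-line and after the gap on its out-line. A point is \emph{left} if it is before both of its gaps, and \emph{right} if it is after both. Otherwise it is \emph{crossing}: it is before the gap on its out-line and after the gap on its in-line.

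A \emph{guard} of $C_j$ is a left point of $C_j$ immediately before $g_j$, or a right point of $C_j$ immediately after $g_{j-1}$. In both cases:
\begin{itemize}[leftmargin=2em]
\item every crossing point of $C_j$ is under the guard;
\item the guard follows, on $\ell_j$, all points of $C_{j+1}$ that are before $g_j$;
\item the guard precedes, on $\ell_{j-1}$, all points of $C_{j-1}$ that are after $g_{j-1}$.
\end{itemize}
The cut is \emph{clean} if every cell with a crossing point has a guard.

Every gap of every line \emph{generates} a clean cut, as follows. Given $g_{j-1}$, consider the points of $C_j$ that are before $g_{j-1}$. Put $g_j$ immediately after the last of them on $\ell_j$, or at the start of $\ell_j$ if there are none. Towards smaller indices use the mirror image of this rule. The guards selected in this way are \emph{leaves}, meaning that they are under no other point.

A \emph{strand} of range $[p,q]$ is a sequence of leaves $x_j\in C_j$, for $p\le j\le q$, in which $x_{j+1}$ immediately precedes $x_j$ on $\ell_j$. Distinct strands of the same range are disjoint. The \emph{cut of the strand} is the one generated by the gap immediately after $x_p$ on $\ell_{p-1}$. By induction, its gap $g_j$ is immediately after $x_j$ for $p\le j\le q$.

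\begin{lem}[Insertion]\label{l:insert}
Inserting a new strand at the gaps of a clean cut of a valid diagram gives a valid diagram.
\end{lem}
\begin{proof}
The new point $x_j$ is a leaf, and the points under it are the crossing points of $C_j$. So a new point can occur in (V1) or (V2) only as $y$, $u$ or $v$. By the three properties above, it can be replaced there by the guard of its cell.
\end{proof}

\subsection{Halves}
We now record one side of a cut, keeping only a colour for each crossing point.

\begin{de}
A \emph{left half} $X$ is a valid diagram $X^\circ$ with \emph{marks} inserted in the lines $\ell_1,\dots,\ell_K$. A mark on $\ell_j$ belongs to cell $j$ and has a colour in $\{1,\dots,d-1\}$. A nonempty sequence of marks on one line is \emph{rising} if its colours strictly increase along the line. We require that there is no antichain $S\subseteq C_j$, possibly empty, and rising sequence $M$ on $\ell_j$ with $S<M$, for which one of the following holds.
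\begin{enumerate}[label=(H\arabic*)]
\item $|S|+|M|=d$, and $S$ is under a point $y$ with $M<y$.
\item There is a nonempty antichain $V\subseteq C_{j+1}$ under a point $v$, with $|S|+|M|+|V|=d$ and $v<S\cup M<V$, and either $S=\emptyset$ or $S$ is under a point $u$ with $V<u$.
\end{enumerate}
A \emph{right half} is the mirror image of a left half, with the order of the colours reversed. Its marks of cell $j$ lie on $\ell_{j-1}$. The \emph{height} of a half is the vector $h=(h_{j,c})$ counting its marks by cell and colour. Its weight is $z^{|X^\circ|}$ times $z^{1/2}$ for each mark.
\end{de}

Deleting points or marks from a half gives a half. A concatenation of left halves is a left half, because a configuration (H1) or (H2) lies in a single factor. The same holds for right halves.

\begin{lem}[Splitting]\label{l:split}
There is a weight-preserving injection from valid diagrams with a clean cut to pairs $(X,Y)$ of a left and a right half of equal height. The points of $X$ are the left points, and its marks are the positions of the crossing points on their out-lines. The right half $Y$ is described in the same way, with right points and in-lines.
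\end{lem}
\begin{proof}
We must choose the colours. Fix a cell. Let $\omega$ be the permutation whose positions are the crossing points in the order of the out-line, and whose values are given by the reversed order of the in-line. Let $\omega'$ be defined in the same way with the two lines exchanged. In both, decreasing subsequences are antichains. Since all crossing points are under a guard, these have length less than $d$.

Let $Q,Q'$ be the RSK recording tableaux of $\omega,\omega'$. Since $\omega'$ is the reverse-complement of $\omega^{-1}$, the tableau $Q'$ is the evacuation of the insertion tableau of $\omega$ \cite[App.~A.1]{Fulton}. So $Q$ and $Q'$ have the same shape, with fewer than $d$ rows, and together they determine $\omega$. Colour the $i$th mark on the out-line by the row of $i$ in $Q$, and the $i$th mark on the in-line by its row in $Q'$. Then the heights agree, and the map is injective.

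We claim that the span of a rising sequence $M$ contains an antichain of $|M|$ crossing points. The entries of $Q$ in that span form a skew tableau whose rectification has the RSK shape of the corresponding factor of $\omega$ \cite[\S5.1]{Fulton}. Its reading word has a decreasing subsequence of length $|M|$, so the rectification has at least $|M|$ rows. The claim follows from Schensted's theorem, and the argument for $Q'$ is the same.

Suppose that $X$ contains (H1) or (H2), and replace $M$ by such an antichain $M'$. A crossing point is under a left point of its cell exactly when it precedes that point on the out-line, and it is otherwise incomparable with it. So $S\cup M'$ is an antichain, and we obtain (V1) or (V2), taking the guard as $u$ if $S=\emptyset$. This contradiction shows that $X$ is a left half, and symmetrically $Y$ is a right half.
\end{proof}

Let $\mathcal L_h$ and $\mathcal R_h$ be the total weights of the left and the right halves with $K$ cells and height $h$. The next inequality treats the two sides as independent.

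\begin{prop}[Gluing]\label{p:glue}
$\sum_h\sqrt{\mathcal L_h\mathcal R_h}\le\mu^{K+1}$.
\end{prop}
\begin{proof}
\emph{Step 1: a construction.} Let $X_1,\dots,X_m$ be left halves and $Y_1,\dots,Y_m$ right halves, all of the same height and with no marks in cells beyond $K$. Add left halves $X_i$ for $1-Kd\le i\le0$ and right halves $Y_i$ for $m<i\le m+Kd$, all of this height, which are fixed in advance and have no points. Concatenate these \emph{blocks} in the order
\[X_{1-Kd}\cdots X_m\,Y_{m+Kd}\cdots Y_1.\]
Put $\Delta(j,c)=(K+1-j)d-c$, which strictly decreases in the lexicographic order on $(j,c)$. Pair the marks of cell $j$ and colour $c$ in $X_i$ with those in $Y_{i+\Delta(j,c)}$, the first with the last, the second with the second last, and so on. Turn each pair into a point of $C_j$, called \emph{long}. The unpaired marks all lie in the added blocks, and we discard them. The original points are called \emph{short}.

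We claim that the resulting diagram is valid. We use three observations.
\begin{itemize}[leftmargin=2em]
\item A short point is under only short points of its own block.
\item Long points of one cell and one colour are comparable. Incomparable long points with marks in a common block form a rising sequence there, by the choice of $\Delta$.
\item On the out-line in a left block, a long point incomparable with a short point comes after it.
\end{itemize}
By the second observation, the antichain in (V1) has a short point. So $y$ and all short points of the antichain lie in one block, which by symmetry we may take to be a left block. The long points of the antichain lie between these short points and $y$ on the out-line. So that block contains (V1) or (H1), which is impossible.

Consider (V2), and suppose first that $V$ has only short points. Then $v$ and $V$ lie in one block, which also contains the positions of $U$ on $\ell_j$. If $U$ has a short point, this block contains $u$ too. So the block contains (V2) if $U$ has no long point, and otherwise it is a left block containing (H2). The case in which $U$ has only short points is symmetric.

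It remains to treat long points $x\in U$ and $x'\in V$. Let their marks lie in $X_i,Y_{i+\Delta}$ and in $X_{i'},Y_{i'+\Delta'}$, respectively, so that $\Delta>\Delta'$. As $v<x$, the point $v$ is short and lies in a block no later than $X_i$. As $x'$ is under $v$, it follows that $i'\le i$. Symmetrically, $x'<u$ and $x$ is under $u$, so $i+\Delta\le i'+\Delta'$. These inequalities contradict $\Delta>\Delta'$, and the claim is proved.

\emph{Step 2: counting.} It suffices to prove the inequality for finite families of halves, with $N$ distinct heights, say. Let $\Sigma$ be the diagram consisting of a single strand of range $[1,K+1]$. Fix $t$, and non-negative integers $t_h$ with sum $t$. Consider the left halves $\Sigma X^{(1)}\Sigma X^{(2)}\cdots\Sigma X^{(t)}$ in which exactly $t_h$ of the $X^{(i)}$ have height $h$, and the right halves formed in the same way. They all have the same height, so Step~1 applies to any $m$ pairs of them.

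The glued diagram determines all its constituents. The points of $C_{K+1}$ identify the copies of $\Sigma$, which divide each line into its pieces, and the added blocks have a fixed layout. The colour of a long point is then given by the offset between its two blocks. The added blocks change the weight by a bounded factor. By Lemma~\ref{l:amp},
\[\Big(\frac{t!}{\prod_ht_h!}\Big)^2\prod_h(\mathcal L_h\mathcal R_h)^{t_h}\le\mu^{2t(K+1)}.\]
Take square roots and sum over all $(t_h)$. This gives $\big(\sum_h\sqrt{\mathcal L_h\mathcal R_h}\big)^t\le(t+1)^N\mu^{t(K+1)}$. Now let $t\to\infty$.
\end{proof}

Put $B_K=\mu^{2K+2}$. The proposition implies
\begin{equation}\label{e:total}
\sum_h\mathcal L_h\mathcal R_h\le B_K.
\end{equation}
In particular, the valid diagrams with $K$ cells have total weight at most $B_K$.

\subsection{Two consequences of gluing}

\begin{lem}[Crossing points]\label{l:cross}
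Consider the valid diagrams with $K$ cells that have a clean cut at which at least $b$ cells have more than $m$ crossing points each. Their total weight is at most $(64d\mu/m)^{b/4}B_K$.
\end{lem}
\begin{proof}
A \emph{run} in a half is a maximal sequence of consecutive marks of one colour on a line. Changing the length of a run to another positive length gives a half again. Group the pairs of halves of equal height into classes, whose members differ only in the lengths of their runs. Within one class, the weight of the pairs of height $h$ is proportional to a product of factors $f(h_{j,c})$, one for each $(j,c)$ that has marks. Here
\[f(k)=\tbinom{k-1}{a-1}\tbinom{k-1}{a'-1}z^k,\]
where $a,a'\ge1$ are the numbers of runs of type $(j,c)$ in the two halves.

We claim that $f(k)\le8(zk)^{-1/2}\sum_if(i)$. For $k\ge\max(a,a',2)-1$, the ratio
\[\rho(k)=\frac{f(k)}{f(k+1)}=\frac1z\Big(1-\frac{a-1}k\Big)\Big(1-\frac{a'-1}k\Big)\]
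satisfies $0\le\rho(k+1)-\rho(k)\le2/(zk)$. Let $0\le i\le\sqrt{zk}/4$. If $\rho(k)\le1$, then $f(k+i)\ge f(k)e^{-2i^2/(zk)}\ge f(k)/2$. If $\rho(k)>1$, then $f(k-i)\ge f(k)(1-4i^2/(zk))\ge f(k)/2$. Summing over $i$ proves the claim.

If $b$ cells have more than $m$ marks, then $b$ coordinates of $h$ exceed $m/d$. Summing over classes and using \eqref{e:total}, we get $\mathcal L_h\mathcal R_h\le(64d\mu/m)^{b/2}B_K$ for every such $h$. By Proposition~\ref{p:glue}, the sum of $\mathcal L_h\mathcal R_h$ over these $h$ is at most $(64d\mu/m)^{b/4}B_K$. Apply Lemma~\ref{l:split}.
\end{proof}

Given a clean cut with halves $X,Y$, a \emph{left place} of cell $j$ is a gap of the line $\ell_j$ of $X^\circ$ at which a single mark gives a left half. \emph{Right places} are defined symmetrically. Given $P$, call a valid diagram \emph{tame} if, at every clean cut, every cell without crossing points has fewer than $P$ left places and fewer than $P$ right places.

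\begin{lem}[Places]\label{l:places}
The valid diagrams with $K$ cells that are not tame have total weight at most $2KB_K(1+z)^{-P}$.
\end{lem}
\begin{proof}
Fix $j$, and suppose that cell $j$ has no crossing points and at least $P$ left places. Put a mark of colour $1$ at each place in any chosen subset, and put equally many marks of colour $1$ at the start of the line $\ell_{j-1}$ of $Y$. Rising sequences of these marks have length one, so we obtain two halves of equal height. Distinct choices give distinct pairs. Summing over subsets multiplies the weight by at least $(1+z)^P$, and \eqref{e:total} applies. Right places are symmetric.
\end{proof}

\subsection{Finding an expensive cut}
Let $n$ be large and $\lambda=\log n$. For a constant $\eta>0$ to be chosen later, put
\[K=\lfloor\eta\lambda\log\lambda\rfloor,\quad k=\Big\lfloor\frac{\lambda}{4\log\mu}\Big\rfloor,\quad r=\lceil\sqrt n\,\rceil,\quad m=\lfloor\sqrt\lambda\rfloor,\quad t=\lceil\lambda\rceil,\quad P=\lambda^3.\]
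In the next two lemmas, $1\le p\le K$ is fixed and all strands have range $[p,p+k-1]$.

\begin{lem}[Many strands]\label{l:strands}
The valid diagrams with $K$ cells that have $|C_p|\ge n/K$ and at most $r$ strands have total weight at most $e^{-\sqrt n}$.
\end{lem}
\begin{proof}
Let $W_i$ be the total weight of the valid diagrams with $K+k$ cells, with $|C_p|\ge n/K$, and with at most $i$ strands. Insert a strand at the cut generated by any gap of $\ell_{p-1}$, using Lemma~\ref{l:insert}. Every other strand of the new diagram is disjoint from the inserted one, so it was already a strand. The old diagram and the gap are determined once the inserted strand is identified. Hence $W_i\,(n/K)z^k\le(i+1)W_{i+1}$. As $\mu^k\le n^{1/4}$, we get
\[W_r\le(2rK\mu^k/n)^rW_{2r}\le(4Kn^{-1/4})^rB_{K+k}\le e^{-\sqrt n}.\qedhere\]
\end{proof}

For $p\le j<p+k-1$, call a strand \emph{low at $j$} if each of $C_j$ and $C_{j+1}$ has at most $m$ crossing points at its cut.

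\begin{lem}[Few low strands]\label{l:low}
Fix $j$. The valid diagrams of size $n$ with $K$ cells that have at least $r/k$ strands low at $j$ have total weight at most $e^{-\lambda^2/3}$.
\end{lem}
\begin{proof}
Let $W$ be this weight. In such a diagram $T$, choose $t$ strands that are low at $j$, and delete all points of $C_j\cup C_{j+1}$ that cross their cuts. This deletes at most $2mt$ points, none of them a leaf, and gives a valid diagram $T'$ of at least the same weight. The chosen strands are strands of $T'$. They have the same cuts as before, since those cuts are determined by leaves.

We count the pairs consisting of $T$ and the chosen strands that give a fixed $T'$. It is enough to specify the strands in $T'$ and, for each deleted point, its cell, the two gaps of $T'$ in which it lies, and its ranks among the deleted points on its two lines. So there are at most $\exp(O(mt\lambda))=\exp(O(\lambda^{5/2}))$ such pairs.

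If $T'$ is tame there are far fewer. Consider a strand of $T'$ at whose cut $C_j$ and $C_{j+1}$ have no crossing points. A single mark at its gap $g_j$ creates neither (H1) nor (H2) in $T'$, since these would require a crossing point in $S$ or $V$. So $g_j$ is a left place for the cut at the ends of all the lines. Hence there are fewer than $P$ such strands, and at most $P^t$ possibilities for the chosen ones.

Next, each deleted point crosses the cut of some chosen strand. By Lemma~\ref{l:split}, and since halves remain halves under deletion, its two gaps are a left place and a right place of its cell at that cut of $T'$. So there are at most $2t\cdot P^2\cdot(2mt)^2$ possibilities for each deleted point. In all, a tame $T'$ arises at most $\exp(O(mt\log\lambda))$ times.

By \eqref{e:total} and Lemma~\ref{l:places},
\[W\binom{\lceil r/k\rceil}{t}\le B_K\,e^{O(\lambda^{3/2}\log\lambda)}+2KB_K(1+z)^{-\lambda^3}e^{O(\lambda^{5/2})}=e^{o(\lambda^2)}.\]
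The binomial coefficient is at least $\exp((\frac12-o(1))\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:layer}]
The quantity $a_n(\sigma)/\mu^n$ is the total weight of the greedy diagrams of size $n$. By Proposition~\ref{p:cost}, those with more than $K$ cells have weight at most $n(1+z)^{-K}$.

Each of the others has a cell $C_p$ with at least $n/K$ points. By Lemmas~\ref{l:strands} and~\ref{l:low}, we may discard a total weight of at most $Ke^{-\sqrt n}+Kke^{-\lambda^2/3}$ and assume two things. There are more than $r$ strands of range $[p,p+k-1]$, and for each $j$ fewer than $r/k$ of them are low at $j$. Then some strand is low at no $j$. At its cut, at least $\lfloor k/2\rfloor$ cells have more than $m$ crossing points. By Lemma~\ref{l:cross}, the remaining weight is at most
\[(64d\mu/m)^{\lfloor k/2\rfloor/4}B_K=\exp\Big(\Big(2\eta\log\mu-\frac1{64\log\mu}+o(1)\Big)\lambda\log\lambda\Big).\]
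For small enough $\eta$, every contribution is at most $\exp(-c\lambda\log\lambda)$ for some $c>0$.
\end{proof}

\begin{question}\label{q:stretch}
Is $a_n(1\oplus\delta_d\oplus1)\le\mu^n\exp(-n^{c})$ for some $c>0$ and all large $n$? For $d=2$, the computations in \cite{CGZ} predict a correction of order $\exp(-C\sqrt n)$.
\end{question}

\section{Recurrences and logarithmic space}\label{s:class}

\begin{proof}[Proof of Theorem~\ref{t:class}]
The first assertion follows from Theorems~\ref{t:stretched} and~\ref{t:layer} and Lemma~\ref{l:G}.

(i) Almost all permutations $\tau$ of length $k-3$ are sum-indecomposable, and each of these gives a pattern $1\oplus1\oplus\tau\oplus1$ covered by Theorem~\ref{t:stretched}. A uniformly random layered pattern of length $k$ has a boundary between layers at each of $k-1$ positions, independently with probability $1/2$. Five consecutive positions produce consecutive layers of sizes $1,2,1$ with probability $1/32$, and then Theorem~\ref{t:stretched} applies. So the proportion of exceptions is at most $(31/32)^{\lfloor(k-1)/5\rfloor}$.

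(ii) By \cite{BWX}, we may replace the first and last layers by increasing sequences without changing $a_n(\sigma)$. If every interior layer has size $1$, the new pattern is increasing. Then the sequence is P-recursive by \cite{Gessel}, and it is in $\sharpL$ by Proposition~\ref{p:FL}. Otherwise the hypothesis shows that the new pattern has the form $\alpha\oplus1\oplus\delta_d\oplus1\oplus\beta$ with $d\ge2$. It is covered by Theorem~\ref{t:layer} if $\alpha,\beta$ are both empty, and by Theorem~\ref{t:stretched} if not.
\end{proof}

\begin{note}
Each pattern of length four has the same counting sequence as $1234$, $1342$ or $1324$. The first two sequences are P-recursive \cite{Gessel,Bona97}. So Proposition~\ref{p:FL} answers the question of \cite{GIP} positively for $22$ of the $24$ patterns of length four. The other two, $1324$ and $4231$, are exactly those for which no recurrence exists.
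\end{note}

\begin{question}\label{q:rest}
Is $a_n(1\oplus\tau\oplus1)$ ever P-recursive when $\tau$ is not increasing? Two cases outside our theorems are $13425$, where Lemma~\ref{l:split} is unavailable, and $132546$, where Lemma~\ref{l:concat} fails.
\end{question}

\begin{question}\label{q:L}
Is there a pattern $\sigma$ for which $a_n(\sigma)$ is in $\sharpL$ but is not P-recursive? A candidate is $12453$, which has a polynomial-time algorithm and a conjectured stretched exponential \cite{Ulf}.
\end{question}

\end{document}
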